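# Nagata compactification for algebraic stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every representable separated morphism of finite type between quasi-compact quasi-separated algebraic stacks is an open immersion followed by a proper representable morphism. For noetherian stacks with affine stabilizers and separated diagonal, all separated morphisms of finite type can be compactified. In particular, equivariant Nagata compactifications exist for all flat group schemes of finite presentation. Over a field they exist as schemes, which removes both normality and linearity from Sumihiro's theorem.

## 1. Introduction

A *compactification* of $f:X\to Y$ is a factorization $X\hookrightarrow\bar X\to Y$ into an open immersion and a proper morphism.

Hashimoto [Ha] constructs the equivariant functor $f^!$ for actions of a flat separated group scheme $G$ of finite type. He notes that the construction would be fairly easy if $G$-morphisms had equivariant compactifications, and he builds a theory of diagrams of schemes to avoid that problem. The problem amounts to compactifying the representable morphism $[X/G]\to[Y/G]$. Compactifiability is also a hypothesis in Neeman's theory of $f^!$ for stacks [Ne].

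To my knowledge, the best previous results are these.

* Nagata [Na] treated schemes, and Conrad–Lieblich–Olsson [CLO] treated algebraic spaces.
* Rydh [R1] treated Deligne–Mumford stacks in characteristic zero, and in general under a tameness condition. Representable morphisms between noetherian stacks with quasi-finite separated diagonal are also known to be compactifiable; see [Ne].
* For stabilizers of positive dimension, Sumihiro [Su] treated linear algebraic groups acting on normal varieties, with a version for certain smooth affine group schemes over a normal base. Brion [Br, Thm. 5.2.2] treated homogeneous spaces of arbitrary algebraic groups.

We prove the following.

**Theorem A.** *Let $f:X\to Y$ be a representable separated morphism of finite type between quasi-compact quasi-separated algebraic stacks. Then $f$ has a compactification with $\bar X\to Y$ representable.*

There is no assumption on stabilizers, singularities or characteristic.

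**Theorem B.** *Let $f:X\to Y$ be a separated morphism of finite type between noetherian algebraic stacks with affine stabilizers and separated diagonal. Then $f$ has a compactification such that $\bar X\to Y$ has finite diagonal.*

For example, every separated stack of finite type over a field with finite stabilizers is open in a proper one. The stabilizers may be wild or non-reduced.

**Corollary C.** *Let $G$ be a flat group scheme of finite presentation over a quasi-compact quasi-separated scheme $S$. Let $f:X\to Y$ be a separated $G$-morphism of finite type between quasi-compact quasi-separated algebraic spaces over $S$.*

1. *There is a $G$-equivariant compactification of $f$ by an algebraic space $\bar X$.*
2. *If $S$ is the spectrum of a field and $X,Y$ are schemes of finite type over it, then $\bar X$ can be chosen to be a scheme.*

We do not claim that $X$ is dense in each fibre of $\bar X$. In characteristic $p$, Theorem B need not produce a Deligne–Mumford compactification of a Deligne–Mumford morphism, and Example 9.1 shows that one need not exist. Whether a wild Deligne–Mumford stack over a field has one is a separate question, related to Rydh's announced wild étalification (see the introduction of [R5]). We do not address it.

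**Method.** We use noetherian induction on closed substacks $Z\subset X$. We attach a compactification of $Z$ to $X$ by a pushout and approximate the result by a stack of finite type. This reduces both theorems to statements about a small open substack of $X$ (§4). Those statements are proved by taking closures in Hilbert spaces and in stacks of branchvarieties (§§5–7).

The combination of pushouts and approximation comes from Temkin's proof of Nagata's theorem [T2] and from Temkin–Tyomkin [TT]. Branchvarieties are due to Alexeev–Knutson [AK].

## 2. Conventions and quoted results

All stacks are algebraic and quasi-separated. "Representable" means representable by algebraic spaces, and "separated" means having proper diagonal. A *presentation* is a smooth surjection of finite type from a scheme. A morphism to a noetherian stack is *projective* if its source is a closed substack of $\mathbb P(\mathcal F)$ for a coherent sheaf $\mathcal F$.

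Let $U$ be open in a noetherian stack $W$. A *$U$-blow-up* $W'\to W$ is a finite sequence of blow-ups in ideals that are the unit ideal on $U$. If $U$ is schematically dense in $W$, it remains so in $W'$. The *strict transform* of $\Gamma\to W$ is the schematic closure of $\Gamma_U$ in $\Gamma\times_WW'$. If $\Gamma_U$ is schematically dense in $\Gamma$, the strict transform is a $\Gamma_U$-blow-up of $\Gamma$.

**(Q1)** [LMB, 15.4, 16.5], [R4, §5]. On a noetherian stack, quasi-coherent sheaves are unions of coherent subsheaves. Hence coherent sheaves and ideals extend from open substacks, and affine morphisms of finite type have projective compactifications. If $W^\circ\subset W$ is open, every $(U\cap W^\circ)$-blow-up of $W^\circ$ extends to a $U$-blow-up of $W$. A representable, separated, quasi-finite morphism is an open immersion followed by a finite morphism (Zariski's main theorem).

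**(Q2)** [AHHR, Thm. 1.8]. Given a closed immersion $Z\to X$ and an affine morphism $Z\to Z'$, the pushout $M$ exists among quasi-separated stacks. The map $Z'\to M$ is a closed immersion, $X\to M$ is affine, and $\mathcal O_M=\mathcal O_X\times_{\mathcal O_Z}\mathcal O_{Z'}$. If $X,Z,Z'$ are affine schemes, so is $M$.

**(Q3)** [R4], [R2, Thms. C, D]. A morphism $M\to Y$ of quasi-compact stacks is an inverse limit of finitely presented morphisms $M_\lambda\to Y$ with affine transition maps. If it is representable, is separated, or has quasi-finite diagonal, the same holds for $M_\lambda\to Y$ for large $\lambda$. If it is of finite type, the maps $M\to M_\lambda$ can be taken to be closed immersions.

**(Q4)** [RG, 5.1.4, 5.7.9, 5.7.11]. Let $U$ be a schematically dense open of a noetherian algebraic space $T$. Every $U$-blow-up of $T$ is the blow-up of a single ideal that is the unit ideal on $U$. An algebraic space of finite type over $T$ that is flat over $U$ has flat strict transform under some $U$-blow-up. If it is separated over $T$ and an isomorphism over $U$, the strict transform can be made an open immersion.

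**(Q5)** [Ro, Thm. 2.5.2], [R3, Thm. 6.3]. A smooth representable morphism $T\to W$ of noetherian stacks factors as $T\to E=\pi_0(T/W)\to W$. The first map is smooth and surjective with geometrically connected fibres. The second is representable, étale and of finite presentation. For a coherent ideal $J\subset\mathcal O_T$ there is a smallest ideal $C\subset\mathcal O_E$ with $J\subset C\mathcal O_T$, called the *content* of $J$. Its formation commutes with arbitrary base change.

**(Q6)** [KM], [AOV, Thm. 3.1]. A finite type morphism $\Gamma\to P$ of noetherian stacks with finite diagonal has a relative coarse space $\Gamma\to\Gamma_c\to P$, compatible with flat base change. The first map is proper, quasi-finite and surjective. The second is representable, separated and of finite type.

**(Q7)** [HR1, Prop. 2.6]. A nonempty reduced noetherian stack with affine stabilizers has a nonempty open substack $[T/\mathrm{GL}_n]$ with $T$ quasi-affine. Such a stack has affine diagonal, and every coherent sheaf on it is a quotient of a vector bundle.

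**(Q8)** The reduced fibre theorem of Bosch–Lütkebohmert–Raynaud, in the form [T1, Thm. 3.5.5]. Let $D\to B$ be a finite type morphism of noetherian schemes, with $B$ integral and geometrically reduced generic fibre. There are an alteration $B'\to B$ and a finite morphism $D'\to D\times_BB'$, an isomorphism on generic fibres, such that $D'\to B'$ is flat with geometrically reduced fibres.

**(Q9)** Let $A$ be a principally polarized abelian variety over an algebraically closed field $\Omega$. There are a proper $\mathbb Z$-scheme $M$, a semi-abelian $M$-scheme $\mathcal G$ acting on a proper $M$-scheme $\mathcal P$, and a point of $M(\Omega)$ at which this is the translation action of $A$ on itself. To obtain $M$, take a finite scheme cover [R2, Thm. B] of the proper moduli stack of Alexeev and Olsson, [Al], [Ol, Thm. 3.6.2].

**(Q10)** [BLR, 7.4/3, 4.4/1]. Over a discrete valuation ring, a semi-abelian scheme with abelian generic fibre is the identity component of the Néron model. Over a normal noetherian scheme, consider a map to a smooth separated group scheme defined on an open subset of a smooth scheme. If that open subset is fibrewise dense and contains all points of codimension at most one, the map extends everywhere (Weil).

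## 3. Blow-ups

Flattening for arbitrary stacks is due to Rydh in unpublished work; see [R5], whose arguments we adapt. We prove the statements that we need.

Let $E\to W$ be a representable étale morphism of noetherian stacks. By generic finiteness and noetherian induction, there are opens
$$\emptyset=W_0\subset W_1\subset\dots\subset W_r=W \tag{1}$$
such that $E$ is finite étale of constant degree over each $(W_i\setminus W_{i-1})_{\rm red}$. It is then finite étale over every thickening of these strata. This property persists after base change.

**Lemma 3.1.** *Let $T\to W$ be a smooth representable morphism of noetherian stacks, and let $U\subset W$ be a schematically dense open. Let $J\subset\mathcal O_T$ be a coherent ideal that is the unit ideal on $T_U$. There is a $U$-blow-up $W'\to W$ such that the locus in $T'=T\times_WW'$ where $J\mathcal O_{T'}$ is invertible is dense in every fibre of $T'\to W'$.*

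*Proof.* Suppose first that $T\to W$ is étale. Fix a filtration (1), and pull it back at each blow-up. Assume inductively that $J$ is invertible over $W_{i-1}$. Let $\mathcal N$ be an ideal on $W_i$ defining the $i$-th stratum, and let $n$ be the degree of $T$ over that stratum.

Let $\tau$ be the image of $J\otimes\mathcal Hom(J,\mathcal O_T)\to\mathcal O_T$. It is the unit ideal wherever $J$ is invertible. If $\tau$ becomes invertible after a $U$-blow-up, so does $J$. Indeed, $\tau$ is then locally generated by a nonzerodivisor $\varphi(x)$ with $x\in J$ and $\varphi\in\mathcal Hom(J,\mathcal O_T)$. The identity $x'\varphi(x)=x\varphi(x')$ shows that $x$ generates the pulled-back ideal, and $x$ is a nonzerodivisor by schematic density.

Over $W_i$ we have $\tau\supset\mathcal N^a\mathcal O_T$ for some $a$. Over $V(\mathcal N^{an})$ the cover is finite étale, so the product of the $n$ conjugates of $\tau$ descends to an ideal there. Let $L\subset\mathcal O_{W_i}$ be its inverse image. Over a strictly henselian local ring of a presentation at a point of the stratum, let $\sigma_1,\dots,\sigma_n$ be the sections of $T$ through the closed fibre. Then
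$$L=\mathcal N^{an}+\prod_j\sigma_j^*\tau=\prod_j\sigma_j^*\tau .$$
Extend $L$ to an ideal on $W$ that is the unit ideal on $U$, and blow it up. Each factor $\sigma_j^*\tau$ becomes invertible. Hence $J$ becomes invertible over $W_i$, which completes the induction.

In general, factor $T\to E\to W$ as in (Q5). By the étale case we may assume that the content $C$ of $J$ is invertible. Then $J=CJ_1$, and minimality of $C$ shows that $J_1$ has content $\mathcal O_E$. By base change, $J_1$ is nonzero on each geometric fibre of $T\to E$. These fibres are integral, and $J$ is invertible outside $V(J_1)$. ∎

**Lemma 3.2.** *Let $U\subset W$ be as above. Let $\Gamma\to W$ be representable, of finite type, and flat over $U$. Its strict transform under some $U$-blow-up is flat. If $\Gamma\to W$ is separated and an isomorphism over $U$, the strict transform can be made an open immersion.*

*Proof.* Choose a presentation $T\to W$. By (Q4), the blow-up of some ideal $J$ solves the problem for $\Gamma_T\to T$. By Lemma 3.1, there is an open $T^\circ\subset T'$ that surjects onto $W'$ and maps to $\mathrm{Bl}_JT$. Pull back the flat strict transform from $\mathrm{Bl}_JT$ to $T^\circ$. By flatness, its part over $U$ is schematically dense, so it is the strict transform over $T^\circ$. Conclude by smooth descent. ∎

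**Lemma 3.3.** *Let $W$ and $P$ be representable, separated and of finite type over a noetherian stack $Y$, with $P$ proper. Suppose they share a schematically dense open $U$. Then some $U$-blow-up of $W$ is open in a $U$-blow-up of $P$.*

*Proof.* Let $\Gamma$ be the schematic closure of $U$ in $W\times_YP$. Both projections are isomorphisms over $U$. By Lemma 3.2, its strict transform $\Gamma'$ is open in a $U$-blow-up $P'$ of $P$. Apply Lemma 3.2 to the proper map $\Gamma'\to W$. This identifies a $U$-blow-up of $W$ with a $U$-blow-up of $\Gamma'$, and the latter extends to $P'$. ∎

**Lemma 3.4.** *Let $X\to Y$ be a representable separated morphism of finite type, with $Y$ noetherian. Let $E\to Y$ be representable, étale, surjective and of finite type. If $X_E\to E$ has a representable compactification, then so does $X\to Y$.*

*Proof.* We use only compactifications in which the given open is schematically dense. They have no nontrivial automorphisms, so their isomorphism classes form an étale sheaf of sets on $Y$. All blow-ups below have centres in the boundary.

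By induction along (1), we may assume that there is an open $V\subset Y$ with two properties: $X_V\to V$ has a compactification $P$, and $E$ is finite étale of degree $n\ge1$ over $N=Y\setminus V$.

Let $E^{(n)}$ be the complement, in the $n$-fold fibre power $E^n$, of the diagonals of $E_N^n$. The sheaf quotient $F=E^{(n)}/\mathfrak S_n$ is representable, étale and of finite presentation over $Y$, and it is an isomorphism over $N$. Over $E^{(n)}$, take the closure of $X_{E^{(n)}}$ in the product of the $n$ pullbacks of the given compactification. This is $\mathfrak S_n$-invariant, so it descends to a compactification $Q$ of $X_F\to F$.

By Lemma 3.3 and (Q1), after blowing up $Q$ we may assume that $Q_V$ is a blow-up of $P_F$. Apply Lemma 3.1 repeatedly to the étale map $P_F\to P$. We get a blow-up $P'\to P$ such that $P'_F\to P_F$ factors through $Q_V$. The strict transform of $Q_V$ under $P'_F\to P_F$ is the graph of this factorization. Thus $P'_F$ is a blow-up of $Q_V$. Extend it to a blow-up $Q'$ of $Q$.

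Now $P'$ and $Q'$ agree over $F_V$. Since $F\times_YF$ is covered by its open diagonal and its part over $V$, they glue along the étale cover $V\sqcup F\to Y$. ∎

## 4. Reduction to a generic statement

Fix a noetherian stack $Y$. Let $\mathbf C$ be one of two classes of $Y$-stacks of finite type:

* $\mathbf R$, those that are representable and separated over $Y$;
* $\mathbf F$, those with finite diagonal over $Y$.

An object of $\mathbf C$ is *compactifiable* if it is open in an object of $\mathbf C$ that is proper over $Y$.

**Proposition 4.1.** *Let $X\in\mathbf C$, and let $Z\subset X$ be a compactifiable closed substack. Then $X$ is a schematically dense open in some $W\in\mathbf C$ in which the closure of $Z$ is proper over $Y$.*

*Proof.* Choose a compactification $Z\subset\bar Z$. After blowing up the boundary, $Z\to\bar Z$ is affine. Form the pushout $M=X\sqcup_Z\bar Z$ by (Q2). It is a quasi-compact $Y$-stack, usually not of finite type.

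Smooth-locally on $M$, the stacks $X,Z,\bar Z,M$ are the spectra of
$$A,\qquad A/I,\qquad B,\qquad C=A\times_{A/I}B .$$
Here $I$ is an ideal of both $A$ and $C$, and $C/I=B$. If $c\in C$ has image $b\in B$ with $D(b)\subset Z$, then $C_c=A_c$. Hence $X\to M$ is an open immersion with complement $\bar Z\setminus Z$. In particular, the stabilizers of $M$ over $Y$ are finite, and they are trivial when $\mathbf C=\mathbf R$.

*Claim.* Let $R$ be a valuation ring with fraction field $K$. Let $a:\operatorname{Spec}R\to M$ send the generic point outside $\bar Z$, and suppose $\mathfrak p$ is the smallest prime sent into $\bar Z$. Then $a(\operatorname{Spec}R_{\mathfrak p})\subset X$.

To prove this, we may extend $R$ so that $a$ comes from a homomorphism $\phi:C\to R$. It extends to $\phi:A\to K$. We have $\mathfrak p=\sqrt{\phi(I)R}$, and $\phi(I)R$ is stable under multiplication by $\phi(A)$. If some $\alpha\in\phi(A)$ were outside $R_{\mathfrak p}$, then $\alpha^{-1}\in\mathfrak pR_{\mathfrak p}=\mathfrak p$. So $\alpha^{-n}\in\phi(I)R$ for some $n$, which gives $1\in\phi(I)R$, a contradiction. Thus $\phi(A)\subset R_{\mathfrak p}$, proving the claim.

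We now show that $M\to Y$ is separated. Its diagonal is representable, quasi-separated and of finite type, so we can use the valuative criterion. Let $a_1,a_2\in M(R)$ lie over the same object of $Y(R)$, and put $H=\operatorname{Isom}_Y(a_1,a_2)$. Assuming $H(K)\ne\emptyset$, we must show $H(R)=H(K)$.

This is clear if neither $a_i$ meets $\bar Z$, or if the generic point maps to $\bar Z$. Otherwise, let $\mathfrak p$ be the smallest prime that one of the $a_i$ sends into $\bar Z$. By the claim, both maps send $\operatorname{Spec}R_{\mathfrak p}$ into $X$. Therefore $H(R_{\mathfrak p})=H(K)\ne\emptyset$. It follows that both maps send $\mathfrak p$ into $\bar Z$, so both restrictions to $R/\mathfrak p$ factor through $\bar Z$. Therefore $H(R/\mathfrak p)=H(\kappa(\mathfrak p))$. Since $R=R_{\mathfrak p}\times_{\kappa(\mathfrak p)}R/\mathfrak p$, (Q2) gives
$$H(R)=H(R_{\mathfrak p})\times_{H(\kappa(\mathfrak p))}H(R/\mathfrak p)=H(K).$$

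By (Q3) there is now an affine morphism $M\to M_0$ with $M_0\in\mathbf C$. The composite $X\to M_0$ is affine and of finite type. Let $W\to M_0$ be a projective compactification of it in which $X$ is schematically dense. The image of $\bar Z$ in $M_0$ is closed and proper over $Y$. Its preimage in $W$ is proper over $Y$ and contains $Z$. ∎

**Proposition 4.2.** *Let $W\in\mathbf C$, and let $Z\subset W$ be closed and proper over $Y$. If $U=W\setminus Z$ is compactifiable, then so is $W$.*

*Proof.* Let $U\subset P$ be a schematically dense compactification. By Zariski's main theorem, $U$ is a schematically dense open in a stack $\Gamma$ finite over $W\times_YP$. The graph maps from $U$ to $U\times_YP$ and to $W\times_YU$ are finite. Hence both projections $a:\Gamma\to W$ and $b:\Gamma\to P$ are isomorphisms over $U$. Moreover, $a$ is proper.

Apply Lemma 3.2 to the relative coarse space $\Gamma_c\to P$. Replace $P$ by the resulting blow-up and $\Gamma$ by its strict transform. Now $b$ is a proper surjection onto an open $O\subset P$. The set
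$$B=O\setminus U=b(a^{-1}(Z))$$
is closed in $P$, because $a^{-1}(Z)$ is proper over $Y$. Put $P^\circ=P\setminus B$, and glue along $U$:
$$\bar W=W\cup_UP^\circ,\qquad \widetilde P=\Gamma\cup_UP^\circ .$$
The map $\widetilde P\to P$ is proper, as one checks over $O$ and $P^\circ$. The map $\widetilde P\to\bar W$ is proper, as one checks over $W$ and $P^\circ$.

Thus $Z\sqcup\widetilde P\to\bar W$ is a proper surjection from a proper $Y$-stack. It follows that $\bar W\to Y$ and its diagonal are universally closed. The diagonal is also separated and quasi-finite, and it is a monomorphism when $\mathbf C=\mathbf R$. Indeed, these are conditions on the relative inertia, so they can be checked on $W$ and $P^\circ$. Hence $\bar W\in\mathbf C$ is proper over $Y$. ∎

Call $U\in\mathbf C$ *good* if every $W\in\mathbf C$ containing $U$ as a schematically dense open has a compactifiable $U$-blow-up.

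**Proposition 4.3.** *Suppose every nonempty reduced object of $\mathbf C$ has a nonempty good open substack. Then every $X\in\mathbf C$ is compactifiable.*

*Proof.* By noetherian induction, assume that $X\neq\emptyset$ and that all closed substacks $Z\subsetneq X$ are compactifiable. If $X$ is not reduced, apply Proposition 4.1 to $Z=X_{\rm red}$. The resulting $W$ is proper.

Suppose $X$ is reduced. Choose a nonempty good open $U$, and apply Proposition 4.1 to $Z=(X\setminus U)_{\rm red}$. We get $X\subset W$ in which the closure $\bar Z$ of $Z$ is proper. The open $W\setminus\bar Z$ meets $X$ in $U$, so it has a compactifiable $U$-blow-up. Extend this to an $X$-blow-up $W'\to W$. The preimage of $\bar Z$ is proper over $Y$ and has compactifiable complement. By Proposition 4.2, $W'$ is compactifiable, and hence so is $X$. ∎

## 5. Two parameter spaces

Let $Q\to Y$ be proper and representable, with $Y$ noetherian. The Hilbert functor $\operatorname{Hilb}(Q/Y)$ is representable, separated and locally of finite type over $Y$.

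Let $\mathcal B(Q/Y)$ be the stack of *branchvarieties*. An object over a $Y$-scheme $S$ is a finite morphism $D\to Q_S$ such that $D\to S$ is flat and finitely presented with geometrically reduced fibres. This is an open substack of the Hilbert stack. So it is algebraic and locally of finite type, with affine diagonal over $Y$ [HR2].

**Lemma 5.1.** *The diagonal of $\mathcal B(Q/Y)\to Y$ is finite. Let $\mathcal H$ be $\operatorname{Hilb}(Q/Y)$ or $\mathcal B(Q/Y)$, and let $X$ be of finite type over $Y$. Then the schematic image of any $Y$-morphism $X\to\mathcal H$ is proper over $Y$.*

*Proof.* We use the following standard fact.

(N) Let $\Lambda$ be a normal domain with fraction field $K$. If $D$ is flat and finitely presented over $\Lambda$ with geometrically reduced fibres, then $\mathcal O_D$ is integrally closed in $\mathcal O_D\otimes K$.

Indeed, an integral element $g/\lambda$ with $0\neq\lambda\in\Lambda$ is regular on the smooth locus, which is normal. The smooth locus is schematically dense in every fibre, hence in $D\otimes\Lambda/\lambda$ (EGA IV, 11.10.10). So $g\in\lambda\mathcal O_D$.

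By (N), a branchvariety over a discrete valuation ring $R$ is the normalization of $Q_R$ in its generic fibre. Generic isomorphisms therefore extend uniquely. The diagonal is thus proper and affine, hence finite.

The second assertion is smooth-local on $Y$, so let $Y$ be affine. Since $X$ has finitely many generic points, it suffices to show that the closure of a point $h\in|\mathcal H|$ is quasi-compact and universally closed over $Y$. We construct an integral scheme $B'$, quasi-compact and universally closed over $Y$, and a map $B'\to\mathcal H$ sending its generic point to $h$. As $\mathcal H$ is separated over $Y$, the image of this map is the closure of $h$, and the assertion follows.

Represent $h$ by $D_K\to Q_K$, where $K$ is the function field of an integral projective $Y$-scheme $B$. For the Hilbert functor, take the closure of $D_K$ in $Q_B$ and flatten it by (Q4).

For branchvarieties, choose finitely many affine étale charts $Q_i$ covering $Q_B$. On each chart, extend the pullback of $D_K$ to a finite $Q_i$-scheme and apply (Q8). Let $B'$ be the normalization of an alteration of $B$ dominating all the resulting alterations. On each $Q_{i,B'}$ we obtain a finite scheme, flat and finitely presented over $B'$ with geometrically reduced fibres. By (N), it is the normalization of $Q_{i,B'}$ in its generic fibre. These schemes therefore glue to a branchvariety over $B'$. ∎

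## 6. Proof of Theorem A

**Proposition 6.1.** *Let $Y$ be a stack of finite type over $\mathbb Z$, and let $y\in|Y|$. There are a proper representable morphism $Q\to Y$ and an open $Q^\circ\subset Q$ such that $Q^\circ$ is a scheme whose image contains $y$.*

*Proof.* We may replace $Y$ by a proper representable $Y$-stack and $y$ by a point above it. So assume that $Y$ is integral with generic point $y$. We write $V$ for a dense open of $Y$, which we shrink freely.

Suppose first that $V$ has affine stabilizers. By (Q7) we may assume $V=[Q^\circ/\mathrm{GL}_n]$ with $Q^\circ$ a scheme. Then $Q^\circ$ is affine over $V$, so it has an immersion into $\mathbb P(\mathcal F)$ for a coherent sheaf $\mathcal F$ on $V$. Extend $\mathcal F$ to $Y$, and let $Q$ be the closure of $Q^\circ$. We reduce the general case to this one.

*Step 1: an abelian torsor.* By generic flatness of the inertia, we may assume that $V$ is a gerbe over an integral scheme $S$. Its geometric generic fibre is $BG$ for a group scheme $G$ of finite type. Put $H=(G^0)_{\rm red}$, so that $G/H$ is finite. Chevalley's structure theorem gives a surjection $H\to A$ onto an abelian variety with affine kernel. After an isogeny, $A$ is principally polarized. Choose $M,\mathcal G,\mathcal P$ as in (Q9).

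After shrinking $S$, these data spread out over a normal integral scheme $S'$ that is finite and surjective over $S$. The map $B_{S'}H\to V$ is finite and surjective. Apply Zariski's main theorem to $B_{S'}H\to Y\times M$, normalize, and take the result as our new $Y$. We now have:

* a normal integral stack $Y$, with a semi-abelian $\mathcal G\to Y$ acting on a proper representable $\mathcal P\to Y$;
* a dense open $V=BH$, over which $\mathcal G$ is an abelian scheme $A$ and $\mathcal P$ is the trivial $A$-torsor;
* an $A$-torsor $\mathcal T=[A/H]\to V$, all of whose positive multiples are stacks with affine stabilizers.

It suffices to find a representable compactification over $Y$ of some positive multiple of $\mathcal T$.

*Step 2: trivializing on a presentation.* Choose a presentation $T\to Y$. A torsor under an abelian variety over a field has finite order. So after replacing $\mathcal T$ by a multiple, it has a section over the complement of a nowhere dense closed subscheme $\Sigma\subset T$.

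Shrink $V$ so that $\Sigma_V\to V$ is flat. By Lemma 3.2, after blowing up and normalizing $Y$, the closure $\Sigma'$ of $\Sigma_V$ is flat over $Y$. It contains no fibre of $T\to Y$. Otherwise, since the fibres are reduced, flatness and Nakayama's lemma would make its ideal vanish near that fibre.

Replace $T$ by $T\setminus\Sigma'$. This is still a presentation, and $\mathcal T$ now has a section $s$ over all of $T_V$.

*Step 3: extending the cocycle.* Put $E=\pi_0(T/Y)$ and $R=T\times_ET$. The first projection $R\to T$ is smooth with geometrically irreducible fibres and has the diagonal section $e$. The two pullbacks of $s$ differ by a cocycle $c:R_V\to\mathcal G_T$ with $c\circ e=0$. We claim that $c$ extends to $R$.

Let $t\in T$ have codimension one. Over $\mathcal O_{T,t}$, the Néron mapping property extends $c$ to a map into the Néron model. The special fibre of $R$ is connected and meets $e$, so the image lies in the identity component. By (Q10), that component is $\mathcal G$. Hence $c$ is defined over all points of $T$ of codimension at most one. In particular, it is defined at all points of $R$ of codimension at most one.

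Next we show that $c$ is defined along $e$. This is an étale-local question. So we may assume that $T=\operatorname{Spec}\Lambda$ is local and normal, and that $R$ is a scheme with completion $\Lambda[[z_1,\dots,z_d]]$ along $e$. Let $\varphi$ be a function on an affine neighbourhood of the zero section of $\mathcal G_T$. The rational function $\varphi\circ c$ is regular at $e(\mathfrak q)$ for every prime $\mathfrak q$ of height at most one. Its Taylor coefficients along $e$ therefore lie in $\bigcap_{\mathfrak q}\Lambda_{\mathfrak q}=\Lambda$. By faithful flatness of completion, it is regular along $e$.

The domain of $c$ thus contains $e(T)$, so it is dense in every fibre of $R\to T$. Weil's theorem (Q10), applied on an étale cover of $R$ by a scheme, proves the claim.

The cocycle identity persists by density. Through the action of $\mathcal G$, the cocycle gives a descent datum on $\mathcal P_T$ for $T\to E$. The descended stack is proper and representable over $E$, and it restricts to $\mathcal T_E$ over $E_V$. Lemma 3.4 now compactifies $\mathcal T\to Y$. ∎

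**Proposition 6.2.** *Let $Y$ be of finite type over $\mathbb Z$. Every nonempty reduced $X\in\mathbf R$ has a nonempty compactifiable open substack.*

*Proof.* Let $x$ be a generic point of $X$, and apply Proposition 6.1 to its image in $Y$. The algebraic space $X\times_YQ^\circ$ has a generic point above $x$. Choose an affine open neighbourhood $O$ of that point and a closed immersion $h:O\to\mathbb A^N_{\mathbb Z}$. Let
$$\Gamma\subset X\times_YQ\times\mathbb P^N$$
be the schematic closure of the graph of $h$. Over the open $O\subset X\times_YQ$, it equals that graph.

Choose an open neighbourhood $U$ of $x$ that lies in the image of $O$ and over which $\Gamma$ is flat. We obtain a morphism
$$\gamma:U\longrightarrow\operatorname{Hilb}(Q\times\mathbb P^N/Y).$$
We show that $\gamma$ is quasi-finite. Fix a geometric point $\eta:\operatorname{Spec}\Omega\to Y$. For $u\in U_\eta(\Omega)$, the fibre $O_u$ is a nonempty open subset of $Q_\eta$.

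Suppose $\gamma(u)=\gamma(u')$ and $q\in(O_u\cap O_{u'})(\Omega)$. Comparing graphs gives $h(u,q)=h(u',q)$. Thus $(u,q)$ and $(u',q)$ are the same $\Omega$-point of $X\times_YQ^\circ$. The fibre of this algebraic space over the point $q$ of the scheme $Q^\circ$ is $X_\eta$, so $u=u'$.

Consequently, as $u$ runs through a fibre of $\gamma$, the opens $O_u$ are pairwise disjoint. There are only finitely many of them, because $Q_\eta$ is noetherian.

By Lemma 5.1, the schematic image of $\gamma$ is proper and representable over $Y$. Zariski's main theorem now compactifies $U$. ∎

*Proof of Theorem A.* Suppose $Y$ is of finite type over $\mathbb Z$. Compactifiable objects of $\mathbf R$ are good by Lemma 3.3. So the theorem follows from Propositions 6.2 and 4.3.

In general, (Q3) makes $X$ a closed substack of a representable, separated, finitely presented $Y$-stack $X_0$. Write $Y=\varprojlim Y_\lambda$ with each $Y_\lambda$ of finite presentation over $\mathbb Z$. Then $X_0$ descends to a representable separated stack of finite type over some $Y_\lambda$ [R2, App. B]. Compactify it there, pull back to $Y$, and take the schematic closure of $X$. ∎

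## 7. Proof of Theorem B

In this section $Y$ is noetherian, with affine stabilizers and separated diagonal. Every object of $\mathbf F$ has the same three properties. The morphism in Theorem B belongs to $\mathbf F$, because its diagonal is proper with affine fibres.

**Lemma 7.1.** *Let $W\in\mathbf F$ carry a vector bundle $\mathcal E$ of positive rank such that each geometric stabilizer group scheme acts faithfully on the corresponding fibre of $\mathbb P(\mathcal E)$. Then $W$ is compactifiable.*

*Proof.* Put $D=\mathbb P(\mathcal E)$. By Theorem A, its coarse space $D_c$ relative to $Y$ is open in a proper representable $Y$-stack $Q$. The map $D\to W\times_YQ$ is representable, proper and quasi-finite, hence finite. Since $D\to W$ is smooth, this is a family of branchvarieties. It defines a morphism
$$\beta:W\longrightarrow\mathcal B(Q/Y).$$
By faithfulness, $\beta$ induces monomorphisms on stabilizers relative to $Y$, so it is representable. By Lemma 5.1, its schematic image $P$ is proper over $Y$ with finite diagonal. The morphism $W\to P$ is representable, separated and of finite type. Apply Theorem A to it. ∎

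**Lemma 7.2.** *Let $U\in\mathbf F$ be integral and of the form $[V/\mathrm{GL}_n]$ with $V$ quasi-affine. Then $U$ is good.*

*Proof.* Let $j:U\to W$ be a schematically dense open immersion with $W\in\mathbf F$. We make successive $U$-blow-ups of $W$ until Lemma 7.1 applies. First blow up the boundary, so that $j$ is affine. It remains affine after further $U$-blow-ups.

Choose a presentation $T\to W$ with $T$ affine. This morphism is separated, because $W$ has separated diagonal. The scheme $T_U$ is affine and $U$ has affine diagonal, so $T_U\to W$ is affine. It therefore has a projective compactification.

By Lemma 3.3 over the base $W$, some $T_U$-blow-up $\mathrm{Bl}_JT$ has an immersion into $\mathbb P(\mathcal F)$, with $\mathcal F$ coherent on $W$. Apply Lemma 3.1 to $J$. We get $W'\to W$ and an open $T^\circ\subset T\times_WW'$ that surjects onto $W'$ and maps to $\mathrm{Bl}_JT$. The induced map $T^\circ\to\mathrm{Bl}_JT\times_WW'$ is an immersion. After renaming, we therefore have a presentation $T\to W$ and an immersion $T\to\mathbb P(\mathcal F)$ over $W$.

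By (Q7), choose a vector bundle $\mathcal E_U$ of rank $r$ surjecting onto $\mathcal F_U$. Since $j$ is affine, the map
$$j_*\mathcal E_U\times_{j_*\mathcal F_U}\mathcal F\longrightarrow\mathcal F$$
is surjective. A sufficiently large coherent subsheaf $\mathcal E$ of its source extends $\mathcal E_U$ and surjects onto $\mathcal F$. Thus $T$ has an immersion into $\mathbb P(\mathcal E)$.

Blow up the $r$-th Fitting ideal of $\mathcal E$, obtaining $W'\to W$. The pullback of $\mathcal E$, modulo sections supported outside $U$, is a vector bundle $\mathcal E'$ [RG, 5.4.3]. Since $T_U$ is schematically dense in $T'=T\times_WW'$, the pulled-back immersion factors through $\mathbb P(\mathcal E')$.

Finally, $T'$ is a scheme. So the stabilizer of a geometric point $w$ of $W'$ acts freely on the nonempty invariant subscheme $T'_w\subset\mathbb P(\mathcal E'_w)$. Its action on $\mathbb P(\mathcal E'_w)$ is therefore faithful, and Lemma 7.1 applies. ∎

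Theorem B now follows from (Q7), Lemma 7.2 and Proposition 4.3. ∎

## 8. Proof of Corollary C

For (1), apply Theorem A to $[X/G]\to[Y/G]$ and pull back along $Y\to[Y/G]$. We may take $X$ schematically dense in $\bar X$.

For (2), let $k$ be the base field. We find a scheme $X'$ and a proper equivariant morphism $X'\to\bar X$ that is an isomorphism over $X$.

Assume first that $G$ is smooth. By Nagata's theorem for schemes and Lemma 3.3, some non-equivariant $X$-blow-up $\mathrm{Bl}_J\bar X$ is a scheme. Apply Lemma 3.1 to $\bar X\to[\bar X/G]$. We get an equivariant $X$-blow-up $X'\to\bar X$ and an open $O\subset X'$ on which $J$ is invertible. For every point $z$ of $X'$, the set $\{g\in G_{\kappa(z)}:gz\in O\}$ is dense. The space $O$ is a scheme, since it has an immersion into $X'\times_{\bar X}\mathrm{Bl}_J\bar X$, which is projective over a scheme.

Let $z\in X'$ be a closed point, so that $\kappa(z)/k$ is finite. Choose an affine open $O_1\subset O$ such that $\{g\in G^0_{\kappa(z)}:gz\in O_1\}$ is nonempty. The complement of this open set has dimension less than $\dim G$. Its image in $G^0$ therefore misses a closed point $g$, with residue field $k'$ say.

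Then $g^{-1}(O_1)_{k'}$ is an affine open of $X'_{k'}$ containing every point above $z$. Remove from $X'$ the closed image of its complement. This leaves a neighbourhood $N$ of $z$ with $N_{k'}$ quasi-affine. By descent, $N$ is quasi-affine. Hence $X'$ is a scheme.

If $G$ is not smooth, then $k$ has characteristic $p>0$. For large $r$, the image $G'$ of the Frobenius homomorphism $G\to G^{(p^r)}$ is smooth. Apply the smooth case to the action of $G'$ on $X^{(p^r)}\subset\bar X^{(p^r)}$. Pull the resulting scheme back along the finite equivariant Frobenius map $\bar X\to\bar X^{(p^r)}$. ∎

In particular, over a field, $B_G^M(\bar X)$ is the compactification of fiber type that Hashimoto asks for in the introduction of [Ha].

## 9. Two limits of Theorem B

Let $R=k[[t]]$ and $K=k((t))$.

**Example 9.1 (Deligne–Mumford compactifications can fail to exist).** Let $k$ have characteristic $p$. The homomorphism $z\mapsto z^p-t^{p-1}z$ induces a separated Deligne–Mumford morphism $B\mathbb G_{a,K}\to B\mathbb G_{a,R}$. Suppose it had a Deligne–Mumford compactification.

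Pulling back to $\operatorname{Spec}R$ would give a proper Deligne–Mumford stack with a $\mathbb G_a$-action. Its generic base point would extend to a section $\sigma$ over a discrete valuation ring $R'$ dominating $R$. Then $\operatorname{Isom}(\sigma,x\cdot\sigma)\to\operatorname{Spec}R'[x]$ would be finite and unramified, with generic fibre $z^p-t^{p-1}z=x$.

The closure of that generic fibre is integral, unramified and dominant over a normal scheme, so it is étale. It therefore equals the normalization $\operatorname{Spec}R'[z]$. But the latter is inseparable on the special fibre, a contradiction.

**Example 9.2 (abelian relative stabilizers must be excluded).** Let $E/K$ be the Tate curve with parameter $t$. The morphism $BE\to\operatorname{Spec}R$ is separated and of finite type. In a compactification, the base point would extend over a discrete valuation ring $R'$ dominating $R$.

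The closure of $E$ in the automorphism group of that extension would be a proper commutative group space over $R'$. For a prime $\ell\ne\operatorname{char}k$, its $\ell^n$-torsion would be finite and unramified for all $n$. This is impossible, since $t^{1/\ell^n}$ generates a ramified extension for large $n$.
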